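\documentclass{elsarticle}
\usepackage{amsmath,amsthm,amssymb,bbm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\def\CC{\mathbbm{C}}
\def\FF{\mathbbm{F}}
\def\EE{\mathbbm{E}}
\def\Id{\mathbbm{1}}
\def\cA{\mathcal{A}}
\def\cT{\mathcal{T}}
\def\cK{\mathcal{K}}
\def\cU{\mathcal{U}}
\def\cP{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}

\begin{frontmatter}
\title{RIPless low-rank matrix recovery from deterministic measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $d\times d$ matrix of rank $r$ can be recovered stably, by trace-norm
minimization, from about $rd$ random linear measurements. We show that
the randomness can be removed. In deterministic polynomial time, we
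construct $rd\,\mathrm{polylog}(d)$ measurements that recover all such
matrices and tolerate both noise and deviations from low rank. If the
overhead is relaxed to $\exp(O((\log\log d)^3))$, the measurements can be
taken to be Pauli observables. This yields a fixed scheme for quantum
state tomography whose numbers of observables, settings and copies are
all optimal up to a factor $d^{o(1)}$. We also obtain explicit subspaces
of nearly full dimension that contain only almost maximally entangled
states. The proof does not use the restricted isometry property (RIP),
which our Pauli measurements violate. It builds inexact dual
certificates from subgroups of the Pauli group that move any given
subspace to nearly orthogonal positions.
\end{abstract}
\end{frontmatter}

\section{Introduction and Results}

The theory of low-rank matrix recovery shows that a matrix is
efficiently determined by little more data than it has degrees of
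freedom \cite{rfp,cr,gross}. Its guarantees are typically probabilistic:
measurements are drawn from an ensemble, and most draws succeed. Much
work has gone into weakening the assumptions on the ensemble. Kueng and
Gross \cite{kg} showed that, for sparse vectors, ``RIPless'' duality
arguments can do without isotropy, and proposed carrying this over to
matrices. Here we ask whether, for matrices, one can do without the
ensemble altogether.

More precisely, let $d=2^n\geq4$ and $X\in\CC^{d\times d}$. (Other
formats can be padded with zeros.) A list $a_1,\dots,a_m$ of unitary
$d\times d$ matrices, with repetitions allowed, defines the
\emph{sampling operator}
\begin{equation*}
  \cA(X):=\sqrt{d/m}\,\big(\tr a_i^*X\big)_{i=1}^m .
\end{equation*}
With this normalization, the list of all $d^2$ Pauli matrices gives an
isometry. Write $\|\cdot\|_p$ for Schatten norms. Given data $z$ with
$\|\cA(X)-z\|_2\leq\eta$, let $X^\star$ be any solution of
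\begin{equation}\label{eqn:program}
  \min_{\bar X}\|\bar X\|_1\quad\text{subject to}\quad
  \|\cA(\bar X)-z\|_2\leq\eta .
\end{equation}
We want a short list with the following two properties.

\begin{description}
\item[Stability] We call $\cA$ \emph{$(r,\tau)$-stable} if
\begin{equation}\label{eqn:stable}
  \|X\|_2\leq\tau\|\cA(X)\|_2+\frac{\|X\|_1}{4\sqrt r}
  \qquad\text{for all }X\in\CC^{d\times d}.
\end{equation}
\item[Explicitness] A list is \emph{explicit} if a deterministic
algorithm computes it from the parameters in time polynomial in $d$.
\end{description}

Let $X_r$ be a best rank-$r$ approximation of $X$. By
Lemma~\ref{lem:error} below, stability implies, for all $X$ and $z$ at
once,
\begin{equation}\label{eqn:error}
\begin{split}
  \|X^\star-X\|_2&\leq4\tau\eta+\|X-X_r\|_1/\sqrt r,\\
  \|X^\star-X\|_1&\leq8\tau\sqrt r\,\eta+4\|X-X_r\|_1 .
\end{split}
\end{equation}
In particular, every matrix of rank at most $r$ is recovered exactly from
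noiseless data. The result we aim to derandomize is the following
standard consequence of Liu's RIP theorem.

\begin{theorem}[\cite{liu}]\label{thm:liu}
A list of $m\geq Crd\log^6d$ independent, uniformly random Pauli matrices
is $(r,C)$-stable with high probability.
\end{theorem}

We prove:

\begin{theorem}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ such that the following holds for all
$d=2^n\geq4$ and $1\leq r\leq d$.
\begin{enumerate}
\item[(a)] There is an explicit list of
\begin{equation*}
  m\leq rd\,\exp\big(C(\log\log d)^3\big)
\end{equation*}
Pauli matrices that is $(r,\tau)$-stable with $\tau=2\sqrt{9+\log r}$.
\item[(b)] There is an explicit list of
\begin{equation*}
  m\leq rd\,\log^Cd
\end{equation*}
unitary matrices that is $(r,\tau)$-stable with $\tau=\log^Cd$.
\end{enumerate}
\end{theorem}

Logarithms are to base two. The constant $C$ is large and has not been
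optimized.

Counting parameters shows that $m\geq rd$ is necessary for any decoder,
even without noise. So giving up randomness costs at most a
polylogarithmic factor, at every rank. We know of no earlier explicit
construction with a guarantee of this kind and $m\leq rd^{1+o(1)}$.

\subsection{Improvements and consequences}

In quantum tomography, commuting observables are measured together, and
the number of different bases matters. The list in part (a) can be
grouped optimally. A \emph{stabilizer basis} is the joint eigenbasis of a
maximal commuting set of Pauli matrices.

\begin{corollary}[Tomography]\label{cor:tomo}
There are at most $4m/d=r\,2^{O(\log^3n)}$ explicit stabilizer bases such
that each Pauli matrix in Theorem~\ref{thm:main}(a) is diagonal in one of
them. Measure $N$ copies of an $n$-qubit state $\rho$ in each basis, and
let $z$ be the empirical estimate of $\cA(\rho)$. If $\rho^\star$
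minimizes $\|\cA(\cdot)-z\|_2$ among density matrices, then
\begin{equation*}
  \EE\|\rho^\star-\rho\|_1\leq8\tau\sqrt{rd/N}+4\|\rho-\rho_r\|_1 .
\end{equation*}
\end{corollary}

Thus $r^2d^{1+o(1)}/\delta^2$ copies give expected error $\delta$ for
every state of rank $r$. At small constant $\delta$, all non-adaptive
single-copy schemes need $\Omega(r^2d)$ copies \cite{haah,lowe}.

The kernels in part (b) are explicit subspaces of codimension at most $m$
on which
\begin{equation*}
  \|X\|_2\leq\mathrm{polylog}(d)\,\sqrt{d/m}\;\|X\|_1 .
\end{equation*}
For $d\leq m\leq d^2/2$, this attains the Gelfand widths of the
trace-norm ball \cite{cd} up to the logarithmic factor. Our main estimate
also gives an explicit version of the entangled subspaces whose existence
was proved by Hayden, Leung and Winter \cite{hlw}.

\begin{corollary}[Entangled subspaces]\label{cor:ent}
For $0<\epsilon\leq\frac12$ there are $n'=n+O(\log^3(n/\epsilon))$ and a
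subspace of $\CC^{2^n}\otimes\CC^{2^{n'}}$ of dimension at least $4^n$ in
which every unit vector has entanglement entropy at least $n-\epsilon$.
A basis can be computed deterministically in time polynomial in the
ambient dimension.
\end{corollary}

\section{Relation with previous work and history}

Recovery from random Pauli coefficients was introduced in
\cite{glfbe,gross}, where inexact dual certificates were constructed for
a fixed matrix. The method was adapted to vectors in \cite{cp} and to
anisotropic ensembles in \cite{kg}. Uniform guarantees came from the RIP
\cite{liu} and from null space inequalities like (\ref{eqn:stable})
\cite{kkrt}. The partial derandomizations in \cite{gkk,krt} replace
Gaussian vectors by designs, but still sample from the design at random.

Earlier deterministic results differ from ours as follows.
\begin{itemize}
\item Forbes and Shpilka \cite{fs} recover all matrices of rank $r$ from
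$O(rd)$ explicit measurements, using an algebraic decoder for exact data.
For positive semidefinite matrices, explicit schemes of this size with
convex decoders appear in \cite{kech,bdk}. These works use fewer
measurements than we do, but give no stability bounds comparable to
(\ref{eqn:error}).

\item Sampling entries along the edges of an expander completes
\emph{incoherent} matrices \cite{hss,bj}. The exact recovery theorem of
\cite{bj} needs of order $r^2d$ entries. Our Lemma~\ref{lem:cert} is a
block version of their mixing argument. We assume no incoherence, and our
bounds are linear in $r$.

\item For vectors, explicit RIP matrices are known for sparsity slightly
above $m^{1/2}$ \cite{bdfkk} and, recently, $m^{2/3-o(1)}$ \cite{km}.
We do not construct RIP maps. Inequality (\ref{eqn:stable}) is a matrix
form of the width property \cite{kt}, whose vector form underlies the
explicit Euclidean sections of \cite{indyk,glr}. The closest commutative
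relative of part (a) is the deterministic sparse Walsh--Hadamard
transform of \cite{ci}, which uses linear lossless condensers.
\end{itemize}

Our tools come from pseudorandomness. Lemma~\ref{lem:growth} is an
entropic form of the hybrid argument of Nisan and Wigderson \cite{nw} and
Trevisan \cite{trevisan}. It uses the weak designs of \cite{rrv} and the
small-bias Pauli channels of Ambainis and Smith \cite{as}. Trevisan's
extractor is known to withstand quantum side information \cite{dpvr}.
Section~\ref{sec:recycle} adapts the classical strategy of Ta-Shma, Umans
and Zuckerman \cite{tuz} for condensers and dispersers, including the use
of one part of a source as a seed for another \cite{nz}.

Flattening a single vector with few explicit unitaries goes back to Indyk
\cite{indyk} and to \cite{fhs}. We have to flatten a whole subspace. This
is a decoupling problem of the type studied in \cite{bfw,bfss}, where the
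explicit families have seed length at least linear in $n$. Our
Lemma~\ref{lem:spread} needs $O(\log^3n)$ bits.

\section{Proof}

The plan is to map every $j$-dimensional subspace, by one of a few fixed
unitaries, close to a ``flat'' one. For flat subspaces, a certificate can
be written down directly. Part (a) is proved in
Section~\ref{sec:certificate} and part (b) in Section~\ref{sec:recycle}.

\subsection{Notation}

A matrix $B$ is a \emph{contraction} if $\|B\|_\infty\leq1$, and an
\emph{isometry} if $B^*B=\Id$. A \emph{state} is a density matrix.
Expectations over lists are uniform. We put $\Lambda=\lceil\log n\rceil$.

The Hermitian Pauli matrices $w_g$ on $n$ qubits are labeled by
$g\in G_n=\FF_2^{2n}$. They satisfy $w_gw_{g'}\propto w_{g+g'}$ and
$w_gw_{g'}=(-1)^{[g,g']}w_{g'}w_g$, with $[\cdot,\cdot]$ the symplectic
form. Let $\xi_i,\zeta_i$ label the bit flip and the phase flip on qubit
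$i$, and set
\begin{equation*}
  Z_\ell=\spn\{\zeta_1,\dots,\zeta_\ell\},\qquad
  G_b=\spn\{\xi_1,\zeta_1,\dots,\xi_b,\zeta_b\}.
\end{equation*}
Conjugation by a \emph{Clifford unitary} permutes the $w_g$ up to signs.
If two linearly independent tuples of labels have the same symplectic
products, some efficiently computable Clifford unitary maps one to the
other. This is Witt's theorem, together with the fact that every
symplectic map is induced by a Clifford unitary. In particular, a
subspace of dimension $b\leq n$ can be mapped into $G_b$.

We allow an additional finite-dimensional tensor factor $E$, on which
Pauli and Clifford matrices act trivially. For a subspace
$V\subset G_n$, write
\begin{equation*}
  X^g=w_gXw_g,\qquad\cT_VX=\EE_{g\in V}X^g .
\end{equation*}
Then $\cT_V\cT_{V'}=\cT_{V+V'}$, and $\cT_V$ multiplies ranks by at most
$|V|$. The map $\cT_{G_b}$ replaces the first $b$ qubits by the maximally
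mixed state.

\begin{definition}
A rectangular matrix $B$ is \emph{$V$-flat} if
$\sum_{g\in V}(BB^*)^g\leq\Id$.
\end{definition}

Flat matrices are contractions. Flatness passes to subspaces of $V$, and
is preserved under right multiplication by contractions. Cut $B$ into the
blocks $B_a=(\langle a|\otimes\Id)B$, $a\in\{0,1\}^b$. Then $B$ is
$Z_b$-flat if and only if each $2^{b/2}B_a$ is a contraction. It is
$G_b$-flat if and only if the horizontal concatenation
\begin{equation}\label{eqn:reshape}
  B^\flat:=2^{b/2}\,[B_a]_{a\in\{0,1\}^b}
\end{equation}
is a contraction.

\subsection{Entropy bounds and pseudorandom objects}

Let $H$ be the von Neumann entropy and $D$ the relative entropy. We use
the monotonicity of $D$ under quantum channels and the identity
$D(\sigma\|\cT_V\sigma)=H(\cT_V\sigma)-H(\sigma)$. We also use the
standard inequalities
\begin{equation}\label{eqn:standard}
  D(\sigma\|\omega)\geq-2\log\tr\sqrt\sigma\sqrt\omega,
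  \qquad\cT_V\sqrt\sigma\leq\sqrt{\cT_V\sigma}.
\end{equation}
They express the monotonicity of R\'enyi divergences in their order and
the operator concavity of the square root (see, e.g., \cite{tomamichel}).

A list of vectors in an $\FF_2$-space has \emph{bias} at most $\lambda$
if $|\EE_g(-1)^{f(g)}|\leq\lambda$ for every non-zero linear functional
$f$.

\begin{proposition}[Small bias \cite{aghp}]\label{prop:bias}
For $t\geq2$, one can efficiently compute a list of $2^t$ vectors in
$\FF_2^N$ with bias at most $N2^{-\lfloor t/2\rfloor}$.
\end{proposition}

Indeed, take $(\mathrm{Tr}(\beta\alpha^i))_{0\leq i<N}$ for
$\alpha,\beta$ in the field with $2^{\lfloor t/2\rfloor}$ elements, and
list each vector twice if $t$ is odd. Each average $\EE_g(-1)^{f(g)}$ is
the fraction of $\alpha$ that are roots of a non-zero polynomial of
degree less than $N$.

\begin{proposition}[Weak designs \cite{rrv}]\label{prop:design}
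For positive integers $p,t,c$, one can efficiently compute sets
$S_1,\dots,S_p\subset\{1,\dots,ct\}$ of size $t$ with
$\sum_{i'<i}2^{|S_i\cap S_{i'}|}\leq p(1+1/c)^t$ for all $i$.
\end{proposition}

Here each set takes one point from each of $t$ blocks of size $c$. A
random choice of $S_i$ has $\EE\,2^{|S_i\cap S_{i'}|}=(1+1/c)^t$, and the
method of conditional expectations finds a choice that does as well on
the sum.

\subsection{Fundamental estimates}

Let $M_0\subset M\subset G_n$ be subspaces. Let $g:\{0,1\}^t\to M$ be a
list of bias at most $\lambda\leq1$ in $M$, and let $S_1,\dots,S_p$ be as
in Proposition~\ref{prop:design}. For a \emph{seed} $y\in\{0,1\}^{ct}$
and $1\leq i\leq p$, put $g_i(y)=g(y|_{S_i})$ and
\begin{equation*}
  M_i(y)=M_0+\spn\{g_{i'}(y'):\ i'<i,\ y'=y\text{ outside }S_i\}.
\end{equation*}
This space does not depend on $y|_{S_i}$. In its definition, $g_{i'}$
takes at most $2^{|S_i\cap S_{i'}|}$ values, so
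\begin{equation}\label{eqn:advice}
  \dim M_i(y)\leq\dim M_0+p(1+1/c)^t .
\end{equation}

\begin{lemma}[Entropy growth]\label{lem:growth}
Choose any $g_i'(y)\in g_i(y)+M_0$, and let $V(y)$ be the span of
$g_1'(y),\dots,g_p'(y)$. For a state $\rho$, set
$\alpha_i(y)=\tr\sqrt{\cT_{M_i(y)}\rho}\,\sqrt{\cT_M\rho}$. Then
\begin{equation*}
  \EE_yH(\cT_{V(y)}\rho)-H(\rho)\geq\sum_{i=1}^p
  \EE_y\Big[1-\log\big(1+\lambda+(1-\lambda)\alpha_i(y)\big)\Big].
\end{equation*}
\end{lemma}

\begin{proof}
Let $V_i$ be the span of $g_1',\dots,g_i'$. Then $V_{i-1}\subset M_i$ and
$M_i+V_i=M_i+\spn\{g_i\}$. Put $\sigma=\cT_{M_i}\rho$ and
$\bar\sigma=\frac12(\sigma+\sigma^{g_i})$. Monotonicity under $\cT_{M_i}$
gives
\begin{equation*}
  H(\cT_{V_i}\rho)-H(\cT_{V_{i-1}}\rho)
  =D(\cT_{V_{i-1}}\rho\,\|\,\cT_{V_i}\rho)\geq D(\sigma\|\bar\sigma).
\end{equation*}
Let $a=\tr\sqrt\sigma\,(\sqrt\sigma)^{g_i}$. Since $\bar\sigma$ commutes
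with $w_{g_i}$, the Cauchy--Schwarz inequality yields
\begin{equation*}
  \tr\sqrt\sigma\sqrt{\bar\sigma}
  =\tr\frac{\sqrt\sigma+(\sqrt\sigma)^{g_i}}2\sqrt{\bar\sigma}
  \leq\sqrt{\frac{1+a}2}.
\end{equation*}
By (\ref{eqn:standard}), the $i$-th increment is at least $1-\log(1+a)$.

Now average over $y|_{S_i}$, which leaves $\sigma$ fixed. The map
$X\mapsto\EE X^{g_i}$ multiplies $w_v$, tensored with any operator on
$E$, by $\EE(-1)^{[g_i,v]}$. It is therefore the identity on the range of
the orthogonal projection $\cT_M$, and has norm at most $\lambda$ on the
complement. Hence $\EE a\leq\beta+\lambda(1-\beta)$, where
$\beta=\tr\sqrt\sigma\,\cT_M\sqrt\sigma$. By (\ref{eqn:standard}) and
$\cT_M\sigma=\cT_M\rho$, we have $\beta\leq\alpha_i$. Apply Jensen's
inequality and sum over $i$.
\end{proof}

Averaging over an $\ell$-dimensional subspace adds at most $\ell$ bits of
entropy. The next lemma nearly attains this bound with a short seed.

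\begin{lemma}[Spreading]\label{lem:spread}
Let $h\geq1$ be an integer, and let $V=Z_\ell$ or, for even $\ell$,
$V=G_{\ell/2}$. There are Clifford unitaries $U_y$ on $n$ qubits,
efficiently computable from $y\in\{0,1\}^\nu$, where
\begin{equation*}
  \nu=\nu(n,h)=O\big((h+\log2n)^2\log2n\big),
\end{equation*}
with the following property. Let $\rho$ be a state of rank at most $2^k$
on $\CC^{2^n}\otimes E$. Suppose that $\sqrt{\cT_{G_n}\rho}$ is within
Frobenius distance $2^{-h}$ of a matrix of operator norm at most
$2^{-s/2}$, and that
\begin{equation}\label{eqn:room}
  \ell\leq s-k-2h-10 .
\end{equation}
If $V=Z_\ell$, suppose also that $E$ is trivial and $s=n$. Then
\begin{equation*}
  \EE_yH\big(\cT_V(U_y\rho U_y^*)\big)\geq H(\rho)+\ell-6\ell\,2^{-h}.
\end{equation*}
\end{lemma}

For trivial $E$, the assumption on $\cT_{G_n}\rho$ always holds with
$s=n$.

\begin{proof}
Every state $\sigma$ has $\|\sqrt\sigma\|_2=1$ and
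$\|\sqrt\sigma\|_1\leq\sqrt{\operatorname{rank}\sigma}$, so
\begin{equation}\label{eqn:overlap}
  \tr\sqrt\sigma\sqrt{\cT_{G_n}\rho}
  \leq2^{-h}+2^{-s/2}\sqrt{\operatorname{rank}\sigma}.
\end{equation}
Taking $\sigma=\cT_{G_n}\rho$ gives $s-k\leq2n+2$. Thus the hypotheses
force $\ell+10\leq2n$, and we may assume this.

We first treat the span $V'$ of the first
$p=\min\{\ell,2\lceil\ell/10\rceil\}$ standard generators of $V$. Note
that $5p\leq\ell+10$, so $p\leq n$, and that $p$ is even if $\ell$ is.
Apply Lemma~\ref{lem:growth} with
\begin{equation*}
  M=G_n,\quad M_0=G_p,\quad c=t=2(h+\lceil\log2n\rceil),\quad
  \lambda=2^{-h}.
\end{equation*}
To define $g_i'$, replace the component of $g_i$ on the first $p$ qubits
by $\xi_i+\sum_{i'<i}\beta_{ii'}\zeta_{i'}$. The $g_i'$ are linearly
independent. For $i'<i$, the product $[g_i',g_{i'}']$ equals
$\beta_{ii'}$ plus a contribution from the other qubits. We can thus
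choose the bits $\beta_{ii'}$ so that the $g_i'$ have the same symplectic
products as the generators of $V'$. Let $U_y$ be a Clifford unitary
mapping $V(y)$ to $V'$.

By (\ref{eqn:advice}) and (\ref{eqn:room}),
$\dim M_i\leq5p\leq s-k-2h$. So (\ref{eqn:overlap}) gives
$\alpha_i\leq2\cdot2^{-h}$. Since $\log(1+x)\leq2x$, the state
$\rho'=\cT_{V'}(U_y\rho U_y^*)$ satisfies
\begin{equation*}
  \EE_yH(\rho')\geq H(\rho)+p(1-6\cdot2^{-h}).
\end{equation*}

Repeat the construction for the remaining $\ell-p$ generators, with a
fresh seed, on the qubits not touched by $V'$. All later unitaries
commute with $\cT_{V'}$. The hypotheses persist:
\begin{itemize}
\item If $V=G_{\ell/2}$, move the first $p/2$ qubits into $E$. The rank
of $\rho'$ is at most $2^{k+p}$. Averaging $\rho'$ over all Pauli
matrices on the remaining qubits gives $\cT_{G_n}\rho$. So $(s,k,\ell)$
becomes $(s,k+p,\ell-p)$.
\item If $V=Z_\ell$, then
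$\rho'=\sum_a\pi_a|a\rangle\langle a|\otimes\rho_a$, with states $\rho_a$
of rank at most $2^k$ on $n-p$ qubits. Such a state has entropy
$H(\pi)+\sum_a\pi_aH(\rho_a)$, so we can treat each $\rho_a$ separately.
Now $(s,k,\ell)$ becomes $(s-p,k,\ell-p)$.
\end{itemize}
The unitaries do not depend on $\rho$, $s$ or $k$. As
$\ell-p\leq\frac45\ell$, there are $O(\log2n)$ rounds, each using at most
$t^2$ bits. Pad the seed so that its length depends only on $n$ and $h$.
\end{proof}

\begin{lemma}[Flattening]\label{lem:flat}
Let $B$ be an isometry with $j$ columns such that $\rho=BB^*/j$ satisfies
the hypotheses of Lemma~\ref{lem:spread}. Then there are $V$-flat
matrices $\tilde B_y$ with
\begin{equation*}
  \EE_y\|U_yB-\tilde B_y\|_2^2\leq6\ell\,2^{-h}j .
\end{equation*}
\end{lemma}

\begin{proof}
Fix $y$ and write $F=U_yB$, $L=2^\ell$ and $N=\sum_{g\in V}(FF^*)^g$. The
matrix $N$ has trace $Lj$ and rank at most $Lj$. It commutes with $w_g$
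for $g\in V$, and its range contains that of $F$. Taking inverses on this
range, put $\tilde B_y=N^{-1/2}F$. Then
$\sum_g(\tilde B_y\tilde B_y^*)^g$ is a projector, so $\tilde B_y$ is
flat.

Let $\pi_1,\dots,\pi_{Lj}$ be the non-zero eigenvalues of $N/(Lj)$,
padded with zeros. Let $\epsilon_y=\log(Lj)-H(\pi)$ be their relative
entropy to the uniform distribution. By the commutation property and
(\ref{eqn:standard}),
\begin{align*}
  \|F-\tilde B_y\|_2^2&=\frac1L\tr N(\Id-N^{-1/2})^2
  \leq j\sum_i\big(\sqrt{\pi_i}-(Lj)^{-1/2}\big)^2\\
  &\leq2j(1-2^{-\epsilon_y/2})\leq j\epsilon_y .
\end{align*}
Lemma~\ref{lem:spread} states that $\EE\epsilon_y\leq6\ell\,2^{-h}$.
\end{proof}

\subsection{Convex geometry}

Let $\sigma_1(X)\geq\sigma_2(X)\geq\dots$ denote the singular values. The
first lemma is standard (cf.\ \cite{kkrt}).

\begin{lemma}[Error bounds]\label{lem:error}
Let $\cA$ be $(r,\tau)$-stable. If $\|X^\star\|_1\leq\|X\|_1$ and
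$\|\cA(X^\star-X)\|_2\leq2\eta$, then (\ref{eqn:error}) holds.
\end{lemma}

\begin{proof}
Put $Y=X^\star-X$. Mirsky's inequality
$\|X+Y\|_1\geq\sum_i|\sigma_i(X)-\sigma_i(Y)|$ gives
$\|Y-Y_r\|_1\leq\|Y_r\|_1+2\|X-X_r\|_1$. Hence
\begin{equation*}
  \|Y\|_1\leq2\sqrt r\,\|Y\|_2+2\|X-X_r\|_1 .
\end{equation*}
Inserting this into (\ref{eqn:stable}) gives the bound on $\|Y\|_2$.
Substituting back gives the bound on $\|Y\|_1$.
\end{proof}

\begin{lemma}[Dyadic criterion]\label{lem:dyadic}
Let $q=8+\lceil\log r\rceil\leq n$. Let $\cA_0,\dots,\cA_{q-1}$ be the
sampling operators of lists of equal length. Suppose that, for all $X$
and all $j=2^k$ with $0\leq k<q$,
\begin{equation}\label{eqn:scale}
  \frac1{\sqrt j}\sum_{i\leq j}\sigma_i(X)\leq\tau_0\|\cA_k(X)\|_2
  +\frac{\|X\|_1}{\sqrt{n2^q}}+\frac{\|X\|_2}{2\sqrt n}.
\end{equation}
Then the concatenated list is $(r,2\tau_0\sqrt q)$-stable.
\end{lemma}

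\begin{proof}
Grouping the singular values dyadically and using
$\sigma_{2^q}\leq2^{-q}\|X\|_1$, we get
\begin{equation*}
  \|X\|_2\leq\Big(\sum_{k<q}2^k\sigma_{2^k}^2\Big)^{1/2}+2^{-q/2}\|X\|_1 .
\end{equation*}
The left side of (\ref{eqn:scale}) is at least $\sqrt j\,\sigma_j$, and
$\sum_k\|\cA_k(X)\|_2^2=q\|\cA(X)\|_2^2$. The triangle inequality thus
yields
\begin{equation*}
  \|X\|_2\leq\tau_0\sqrt q\,\|\cA(X)\|_2+2^{1-q/2}\|X\|_1
  +\tfrac12\|X\|_2 .
\end{equation*}
Rearrange and use $2^q\geq256r$.
\end{proof}

The last lemma of this section is needed only for part (b). For a list
$\cU$ of unitaries on at most $n$ qubits, let $\cK(\cU,b)$ be the convex
hull of all $U^*B$ with $U\in\cU$ and $B$ a $G_b$-flat matrix. The number
of columns will be clear from the context. These sets are compact and
closed under right multiplication by contractions.

\begin{lemma}[Duality]\label{lem:duality}
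Let $\cK=\cK(\cU,b)$, $j\leq2^n$ and $0<\epsilon<1$. Suppose that for
every isometry $F$ with $j'$ columns, $\epsilon^2j\leq j'\leq j$, some
$K\in\cK$ has $\operatorname{Re}\tr F^*K\geq j'/\mu$. Then every
contraction with $j$ columns is within Frobenius distance
$\epsilon\sqrt j$ of $(n+1)\mu\,\cK$.
\end{lemma}

\begin{proof}
Let $Y=\sum_i\sigma_iu_iv_i^*$ have $j$ columns, and put
$\phi=\max_{K\in\cK}\operatorname{Re}\tr Y^*K$. By the separation
theorem, it suffices to show
$\|Y\|_1\leq(n+1)\mu\phi+\epsilon\sqrt j\,\|Y\|_2$.

For $i\geq\epsilon^2j$ with $\sigma_i>0$, let $K$ be given by the
hypothesis for $F=[u_1,\dots,u_i]$. The matrix
\begin{equation*}
  K'=K\operatorname{diag}(\sigma_i/\sigma_1,\dots,\sigma_i/\sigma_i)\,
  [v_1,\dots,v_i]^*
\end{equation*}
lies in $\cK$, and $\tr Y^*K'=\sigma_i\tr F^*K$. So
$\sigma_i\leq\mu\phi/i$, and these terms sum to at most $(n+1)\mu\phi$.
The terms with $i<\epsilon^2j$ sum to at most $\epsilon\sqrt j\,\|Y\|_2$.
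\end{proof}

\subsection{Construction of the certificate}\label{sec:certificate}

Let $V\subset G_n$ have basis $v_1,\dots,v_\ell$. The \emph{syndrome} of
$w_g$ is $([v_i,g])_i\in\FF_2^\ell$. Given a list $\Gamma$ in
$\FF_2^\ell$, let $\Omega(V,\Gamma)$ list, for each $\gamma\in\Gamma$,
all $d^2/2^\ell$ Pauli matrices with syndrome $\gamma$.

\begin{lemma}[Inexact certificate]\label{lem:cert}
Let $\Gamma$ have bias at most $\lambda$, and let $\cA_\Omega$ be the
sampling operator of $\Omega(V,\Gamma)$. If $B,B'$ are $V$-flat
$d\times j$ matrices, then for all $X$,
\begin{equation*}
  |\tr B^*XB'|\leq\sqrt j\,\|\cA_\Omega(X)\|_2+\lambda\|X\|_1 .
\end{equation*}
\end{lemma}

\begin{proof}
Put $L=2^\ell$ and $Y_0=BB'^*$. Flatness says that the concatenations
$K=[w_gB]_{g\in V}$ and $K'=[w_gB']_{g\in V}$ are contractions. For any
scalars $c_g$, the matrix
\begin{equation}\label{eqn:factor}
  \sum_{g\in V}c_gY_0^g=K\big(\operatorname{diag}(c)\otimes\Id_j\big)K'^*
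\end{equation}
therefore has operator norm at most $\max_g|c_g|$ and rank at most $Lj$.

Let $\chi_\gamma(\sum_ix_iv_i)=(-1)^{x\cdot\gamma}$. Then
$\cP_\gamma X=\EE_{g\in V}\chi_\gamma(g)X^g$ is the orthogonal projection
onto the span of the Pauli matrices with syndrome $\gamma$. In
particular,
$\|\cA_\Omega(X)\|_2^2=L\,\EE_{\gamma\in\Gamma}\|\cP_\gamma X\|_2^2$. Our
certificate is
\begin{equation*}
  Y=L\,\EE_{\gamma\in\Gamma}\cP_\gamma Y_0
   =Y_0+\sum_{g\in V\setminus\{0\}}
    \big(\EE_\gamma\chi_\gamma(g)\big)Y_0^g .
\end{equation*}
By (\ref{eqn:factor}), $\|Y-Y_0\|_\infty\leq\lambda$ and
$\|L\cP_\gamma Y_0\|_2\leq\sqrt{Lj}$. Consequently
\begin{equation*}
  |\tr Y_0^*X|\leq\sqrt{Lj}\;\EE_\gamma\|\cP_\gamma X\|_2+\lambda\|X\|_1
  \leq\sqrt j\,\|\cA_\Omega(X)\|_2+\lambda\|X\|_1 .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Let $q=8+\lceil\log r\rceil$ and $h=2\Lambda+7$. If $q>n-2h-10$, or if
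$n$ is below an absolute constant, then $d\leq rn^{O(1)}$. In that case
the list of all Pauli matrices proves both parts of the theorem. We
exclude it from now on.

Put $u=q+3\Lambda+1$. For $j=2^k$ with $k<q$, let $\ell=n-k-2h-10$.
Proposition~\ref{prop:bias} gives a list $\Gamma$ of $2^{u-k}$ vectors in
$\FF_2^\ell$ with bias
\begin{equation}\label{eqn:lambda}
  \lambda\leq n\,2^{-(u-k-1)/2}\leq\sqrt{j/(n2^q)} .
\end{equation}
Take the $U_y$ from Lemma~\ref{lem:spread} with $V=Z_\ell$. The $k$-th
list consists of all matrices
\begin{equation*}
  U_y^*wU_y,\qquad y\in\{0,1\}^\nu,\quad w\in\Omega(Z_\ell,\Gamma).
\end{equation*}
Up to irrelevant signs, these are Pauli matrices. Their number,
$2^{\nu+u+2h+10}d$, does not depend on $k$. As $\nu=O(\log^3n)$, the
total over all $k$ is $rd\,2^{O(\log^3n)}$.

Given $X$, let the columns of $B$ and $B'$ be its first $j$ left and
right singular vectors, so that $\tr B^*XB'=\sum_{i\leq j}\sigma_i(X)$.
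Lemma~\ref{lem:flat} provides flat matrices $\tilde B_y,\tilde B_y'$. All
matrices involved are contractions, so
\begin{equation*}
  \EE_y\big\|U_yBB'^*U_y^*-\tilde B_y\tilde B_y'^*\big\|_2
  \leq2\sqrt{6n2^{-h}j}\leq\frac{\sqrt j}{2\sqrt n}.
\end{equation*}
Apply Lemma~\ref{lem:cert} to $\tilde B_y,\tilde B_y'$ and $U_yXU_y^*$,
and average over $y$. Since
$\EE_y\|\cA_\Omega(U_yXU_y^*)\|_2\leq\|\cA_k(X)\|_2$, this gives
(\ref{eqn:scale}) with $\tau_0=1$. Lemma~\ref{lem:dyadic} completes the
proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tomo}]
The Pauli matrices on $b$ qubits are covered by $2^b+1$ explicit
commuting sets \cite{bbrv}. This settles the case of the full list.
Otherwise, fix $k$, $y$ and $\gamma$. On the first $\ell$ qubits, the
matrices with syndrome $\gamma$ have labels
$\sum_i(\gamma_i\xi_i+\beta_i\zeta_i)$ with $\beta$ arbitrary. Those with
the same value of $\beta\cdot\gamma$ commute there. So
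$2(2^{n-\ell}+1)\leq4d/2^\ell$ commuting sets cover all $d^2/2^\ell$
matrices, and $4m/d$ bases suffice in total.

Each number $\tr a_i\rho$ is estimated without bias and with variance at
most $1/N$. Hence $\eta=\|\cA(\rho)-z\|_2$ satisfies $\EE\eta^2\leq d/N$.
All states have trace norm one, so Lemma~\ref{lem:error} applies.
\end{proof}

The same description shows that the list contains $d/2$ distinct
commuting Pauli matrices. A joint pure eigenstate $\rho$ of these has
$\|\cA(\rho)\|_2^2\geq d^2/(2m)$. So the RIP fails, already at rank one,
whenever $m=o(d^2)$.

\begin{proof}[Proof of Corollary~\ref{cor:ent}]
Let $h=\lceil\log(12n/\epsilon)\rceil$. Apply Lemma~\ref{lem:spread} on
$2n+2h+10$ qubits, with $k=0$ and with $V$ consisting of all labels on
the first $n$ qubits. For a unit vector $\psi$, let $\omega_y$ be the
reduced state of $U_y\psi$ on these $n$ qubits. The entropy in the lemma
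equals $n+H(\omega_y)$, so $\EE_yH(\omega_y)\geq n-\epsilon$. Take the
range of the isometry
$\psi\mapsto2^{-\nu/2}\sum_yU_y\psi\otimes|y\rangle$. The image of $\psi$
has reduced state $\EE_y\omega_y$, and the claim follows from the
concavity of $H$.
\end{proof}

\subsection{Recycling the seed}\label{sec:recycle}

The overhead in part (a) comes from listing all seeds. We now read the
seed off some of the qubits, and use it to control a unitary on the
others. This needs a preliminary step, which handles subspaces of almost
full dimension with only $n^{O(1)}$ unitaries.

In this section, $n$ exceeds an absolute constant, implied constants are
absolute, and distances are Frobenius distances.

\begin{lemma}[Small deficiency]\label{lem:small}
Let $k,b\geq0$ and $n'\leq n$ be integers with
$2b+\Lambda\leq n'-k\leq\Lambda^9$. There is an explicit list $\cU$ of
$n^{O(1)}$ unitaries on $n'$ qubits such that every $2^{n'}\times2^k$
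contraction is within $2^{-\Lambda^3}2^{k/2}$ of $2(n+1)\cK(\cU,b)$.
\end{lemma}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem:duality} with
$\epsilon=2^{-\Lambda^3}$ and $\mu=2$. Let $F$ be an isometry with $j'$
columns, $2^{k-2\Lambda^3}\leq j'\leq2^k$, and let $\rho=FF^*/j'$. Then
$H(\rho)\geq n'-2\Lambda^9$, so the entropy can grow by at most
$2\Lambda^9$.

Set $p=\Lambda^{32}$. Let $M\subset G_{n'}$ have dimension
$N\geq(2p)^5$. Apply Lemma~\ref{lem:growth} with $M_0=0$, $c=10$,
$t=2\lceil\log2N\rceil$ and $\lambda=\frac12$. The terms on its right
side satisfy
\begin{equation*}
  -\log\Big(1-\frac{1-\alpha_i}4\Big)\geq\frac{1-\alpha_i}4
  =\frac18\big\|\sqrt{\cT_{M_i}\rho}-\sqrt{\cT_M\rho}\big\|_2^2 .
\end{equation*}
So one of the $p\,2^{10t}=N^{O(1)}$ spaces $M'=M_i(y)$ has
\begin{equation*}
  \big\|\sqrt{\cT_{M'}\rho}-\sqrt{\cT_M\rho}\big\|_2
  \leq4\sqrt{\Lambda^9/p}.
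\end{equation*}
By (\ref{eqn:advice}), all of these spaces have dimension at most
$2pN^{0.28}\leq\sqrt N$.

Start from $M=G_{n'}$ and iterate until the dimension is below $(2p)^5$.
This takes at most $\Lambda$ steps. As $\log N$ at least halves in each
step, the possible outcomes form an explicit list of $n^{O(1)}$ spaces,
independent of $\rho$. With $h=\lfloor10\log\Lambda\rfloor$, one of them
satisfies
\begin{equation}\label{eqn:condensed}
  \big\|\sqrt{\cT_M\rho}-2^{-n'/2}\Id\big\|_2
  \leq4\Lambda^{-10.5}\leq2^{-h}.
\end{equation}

For each space $M$ in the list, fix a Clifford unitary $U_M$ mapping it
into $G_{n_1}$, where $n_1=\min\{n',(2p)^5\}$. The square of the left
side of (\ref{eqn:condensed}) is $2-2^{1-n'/2}\tr\sqrt{\cT_M\rho}$. By
(\ref{eqn:standard}), it does not increase when $M$ is enlarged. Thus
$U_M\rho U_M^*$ satisfies the hypotheses of Lemma~\ref{lem:spread} on the
first $n_1$ qubits, with $E$ the other qubits, $s=n'$ and $V=G_b$. The
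seed length is $O(\log^3\Lambda)=O(\Lambda)$.

Let $\cU$ list all products $U_yU_M$. By Lemma~\ref{lem:flat}, there are
$U\in\cU$ and a $G_b$-flat $\tilde F$ with
$\|UF-\tilde F\|_2^2\leq6\Lambda^92^{-h}j'\leq j'/4$. This gives
$\operatorname{Re}\tr F^*U^*\tilde F\geq j'/2$.
\end{proof}

\begin{lemma}[Decomposition into flat matrices]\label{lem:decomp}
Let $0\leq k\leq n-\Lambda$ and $b=\lfloor(n-k-\Lambda)/2\rfloor$. There
is an explicit list $\cU$ of $n^{O(1)}$ unitaries such that every
$d\times2^k$ contraction is within $2^{1-\Lambda^2}2^{k/2}$ of
$n^{O(1)}\cK(\cU,b)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:small}, we may assume $n-k>\Lambda^9$. Put
$\Theta=\Lambda^8$ and $b_1=\lfloor(n-k)/2\rfloor-\Theta$. Steps 1--4
verify the hypothesis of Lemma~\ref{lem:duality} for $b_1$, and Step 5
passes from $b_1$ to $b$. Let $F$ be an isometry with $j'$ columns, where
$2^{k-2\Lambda^2}\leq j'\leq2^k$.

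\emph{Step 1: splitting the qubits.}
Let $\rho_i$ be the reduced state of $FF^*/j'$ on the last $n-i$ qubits.
Put $\theta_i=2^{\Theta-(n-i)}$, and let $m_i$ be the sum of the
eigenvalues of $\rho_i$ that are at least $\theta_i$. Then $m_0=1$ and
$m_n=0$. Fix $i\geq1$ with $m_{i-1}-m_i\geq1/n$, and write
$\theta=\theta_i$.

The part of $\rho_{i-1}$ counted by $m_{i-1}$ has rank at most
$2/\theta$. Its partial trace over one qubit has rank at most $4/\theta$
and is dominated by $\rho_i$. So the largest $\lfloor4/\theta\rfloor$
eigenvalues of $\rho_i$ sum to at least $m_{i-1}$. Among them, those
below $\theta/(8n)$ contribute at most $1/(2n)$, and those that are at
least $\theta$ contribute at most $m_i$. The spectral projector $Q$ of
$\rho_i$ for the interval $[\theta/(8n),\theta)$ therefore satisfies
\begin{equation}\label{eqn:window}
  \tr Q\rho_i\geq\frac1{2n},\qquad
  \operatorname{rank}Q\leq\frac{8n}\theta,\qquad
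  \|Q\rho_iQ\|_\infty\leq\theta .
\end{equation}

\emph{Step 2: a piece of $F$.}
The contraction $F_Q=(\Id\otimes Q)F$ has $\|F_Q\|_2^2\geq j'/(2n)$. So
the number $j''$ of its singular values that are at least $1/(2\sqrt n)$
satisfies $j''\geq j'/(4n)$. Let the isometries $B$ and $R$ collect the
corresponding left and right singular vectors. Then $(\Id\otimes Q)B=B$
and $BB^*\leq4nF_QF_Q^*$. Writing $\tr_1$ for the partial trace over the
first $i$ qubits, we obtain
\begin{equation}\label{eqn:piece}
  \tr(FR)^*B\geq\frac{j''}{2\sqrt n},\qquad
  \|\tr_1BB^*\|_\infty\leq16n^2\theta j'' .
\end{equation}
Put $k'=n-i-\Theta+\Lambda+3$, so that
$8n/\theta\leq2^{k'}\leq16n/\theta$. By (\ref{eqn:window}), $k'\geq0$,
and we can factor
\begin{equation*}
  B=(\Id\otimes W)J .
\end{equation*}
Here $W$ is an isometry from $E=\CC^{2^{k'}}$ to the last $n-i$ qubits,
and $J$ is an isometry from $\CC^{j''}$ to $\CC^{2^i}\otimes E$.

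\emph{Step 3: flattening both factors.}
By (\ref{eqn:piece}), $\|\cT_{G_i}(JJ^*/j'')\|_\infty\leq2^{-s}$ for
$s=n-\Theta-2\Lambda-4$. Condition (\ref{eqn:room}) holds with
$\ell=2b_1$ and $h=2\Lambda^3$. (As shown after (\ref{eqn:overlap}), this
forces $b_1\leq i$.) Lemma~\ref{lem:flat} gives unitaries $U_y$ on the
first $i$ qubits, with seed length $\nu=O(\Lambda^7)$, and $G_{b_1}$-flat
matrices $\tilde J_y$ such that
\begin{equation}\label{eqn:J}
  \EE_y\|U_yJ-\tilde J_y\|_2^2\leq6n\,2^{-2\Lambda^3}j'' .
\end{equation}

Next, $2\nu+\Lambda\leq(n-i)-k'\leq\Lambda^9$. So Lemma~\ref{lem:small}
gives a list $\cU'$ on the last $n-i$ qubits and a matrix
$\hat W\in2(n+1)\cK(\cU',\nu)$ within $2^{-\Lambda^3}2^{k'/2}$ of $W$. By
(\ref{eqn:piece}),
\begin{equation}\label{eqn:W}
  \|B-(\Id\otimes\hat W)J\|_2^2
  \leq\|W-\hat W\|_2^2\,\|\tr_1JJ^*\|_\infty
  \leq256n^3\,2^{-2\Lambda^3}j'' .
\end{equation}

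\emph{Step 4: reading off the seed.}
Let $U_c=\sum_yU_y\otimes|y\rangle\langle y|\otimes\Id$, where $y$ is
held by qubits $i+1,\dots,i+\nu$. Let $\cU_1$ list the products
$U_c(\Id\otimes U')$ for all admissible $i$ and all $U'\in\cU'$. This
list has $n^{O(1)}$ entries and does not depend on $F$.

Consider one term $U'^*\tilde W$ of the convex combination defining
$\hat W$. The matrix $\tilde W$ is $G_\nu$-flat, hence $Z_\nu$-flat. So
$\tilde W=2^{-\nu/2}\sum_y|y\rangle\otimes W_y$ with contractions $W_y$.
Writing the seed register first, we have
\begin{equation*}
  U_c(\Id\otimes\tilde W)J
  =2^{-\nu/2}\sum_y|y\rangle\otimes(\Id\otimes W_y)U_yJ .
\end{equation*}
Replace each $U_yJ$ by $\tilde J_y$. The squared distance moved is
bounded by (\ref{eqn:J}). The resulting matrix is $G_{b_1}$-flat: its
reshaping (\ref{eqn:reshape}) is a vertical stack of the $2^\nu$ matrices
$2^{-\nu/2}(\Id\otimes W_y)\tilde J_y^\flat$, each of norm at most
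$2^{-\nu/2}$.

Together with (\ref{eqn:W}), this shows that $B$ is within
$n^{O(1)}2^{-\Lambda^3}\sqrt{j''}$ of $2(n+1)K$ for some
$K\in\cK(\cU_1,b_1)$. Since $\|FR\|_2=\sqrt{j''}$, the first inequality
in (\ref{eqn:piece}) gives
\begin{equation*}
  \operatorname{Re}\tr F^*(KR^*)\geq\frac{j''}{8(n+1)\sqrt n}
  \geq\frac{j'}{n^{O(1)}} .
\end{equation*}
By Lemma~\ref{lem:duality}, every $d\times2^k$ contraction is within
$2^{-\Lambda^2}2^{k/2}$ of $n^{O(1)}\cK(\cU_1,b_1)$.

\emph{Step 5: the remaining qubits.}
If $B_1$ is $G_{b_1}$-flat with $2^k$ columns, then $B_1^\flat$ is a
$2^{n-b_1}\times2^{k+b_1}$ contraction. We have
\begin{equation*}
  2(b-b_1)+\Lambda\leq n-k-2b_1\leq2\Theta+1\leq\Lambda^9 .
\end{equation*}
Apply Lemma~\ref{lem:small} to $B_1^\flat$ with parameter $b-b_1$, and
undo the reshaping. It follows that $B_1$ is within
$2^{-\Lambda^3}2^{k/2}$ of $2(n+1)\cK(\cU_2,b)$, for a fixed list $\cU_2$
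acting on the last $n-b_1$ qubits. Let $\cU$ list all products $U_2U_1$
with $U_1\in\cU_1$ and $U_2\in\cU_2$. The total error is at most
$(2^{-\Lambda^2}+n^{O(1)}2^{-\Lambda^3})2^{k/2}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Keep $q$ from part (a). For $j=2^k$ with $k<q$, take $b$ and $\cU$ from
Lemma~\ref{lem:decomp}, and let $\mu=n^{O(1)}$ be the factor in front of
$\cK(\cU,b)$. By repeating entries, make $|\cU|$ a power of two. Choose
$\Gamma$ in $\FF_2^{2b}$ as in part (a), but with $u$ increased by
$4\lceil\log\mu\rceil$. Then $\mu^2\lambda$ obeys the final bound in
(\ref{eqn:lambda}). The $k$-th list consists of all unitaries
\begin{equation*}
  U^*wU',\qquad U,U'\in\cU,\quad w\in\Omega(G_b,\Gamma).
\end{equation*}
Its length is a power of two and is at most
$|\cU|^22^{u+\Lambda+1}d=rd\,n^{O(1)}$. Repeating whole lists equalizes
their lengths without changing $\|\cA_k(X)\|_2$.

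Given $X$, define $B,B'$ as in part (a). Approximate them by
$\hat B,\hat B'\in\mu\cK(\cU,b)$, using Lemma~\ref{lem:decomp}. Then
\begin{equation*}
  \|BB'^*-\hat B\hat B'^*\|_2\leq(1+\mu)2^{1-\Lambda^2}\sqrt j
  \leq\frac{\sqrt j}{2\sqrt n}.
\end{equation*}
Expand both convex combinations and apply Lemma~\ref{lem:cert} to each
matrix $UXU'^*$. Since
$\|\cA_\Omega(UXU'^*)\|_2\leq|\cU|\,\|\cA_k(X)\|_2$, we get
\begin{equation*}
  |\tr\hat B^*X\hat B'|
  \leq\mu^2|\cU|\sqrt j\,\|\cA_k(X)\|_2+\mu^2\lambda\|X\|_1 .
\end{equation*}
Hence (\ref{eqn:scale}) holds with $\tau_0=n^{O(1)}$, and
Lemma~\ref{lem:dyadic} completes the proof.
\end{proof}

\section{Conclusion and Outlook}

We have shown that stable and uniform recovery of low-rank matrices is
possible from a deterministic set of measurements of nearly minimal size.
Dual certificates are well suited to this task. They may depend on the
matrix in an arbitrary way, and they only have to be found for a flat
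approximation of it.

Three questions remain open. First, we do not know whether Pauli
measurements and polylogarithmic overhead can be had at the same time.
Shortening the seed in Lemma~\ref{lem:spread} to $O(h+\log n)$ would
suffice. Second, Gaussian measurements achieve $m=O(rd)$ with constant
$\tau$, and our constructions do not. Third, we give no explicit map with
the rank-$r$ RIP and $rd^{1+o(1)}$ measurements. That would require an
upper bound on $\|\cA(X)\|_2$, which the present method does not provide.

\end{document}
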